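\documentclass[leqno,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{pf}{\noindent{\it Proof. --- }}{\hfill\rule{1.3mm}{2mm}\par\medskip}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Res}{\operatorname{Res}}

\title{Positive product formulas in type $A$\\ for $\beta=3,5,6,8,12$}
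\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the positive product formula for the Jack polynomials with positive arguments, the Heckman--Opdam hypergeometric functions and the Bessel functions of type $A$, in every rank, for the multiplicities $k=\frac32,\frac52,3,4,6$. Thus $\beta$-addition and $\beta$-multiplication of spectra are given by probability measures for $\beta=3,5,6,8,12$. The proof uses an explicit measure on real plane curves.
\end{abstract}

\section{Introduction}

A family of special functions has the hypergroup property when the product of the values of each member at two points is an average of its values, with respect to a probability measure common to the whole family. One then gets a convolution, and a description of all the Markov operators which are diagonal in the family. For Jacobi polynomials this is Gasper's theorem \cite{Gas}, which Carlen, Geronimo and Loss \cite{CGL} derived from an auxiliary model. Bakry and Zribi \cite{BZ} found such a model for the polynomials of the root system $A_2$ with multiplicity $k\geq1/2$, and raised the question for the other Heckman--Opdam families. The same question is a standing conjecture for the non-compact and flat versions of these families \cite{RV}. In type $BC$, continuous series of examples were obtained by interpolating between Grassmannians \cite{Ros,RR}.

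Type $A_{N-1}$ has a single parameter $\beta=2k$, and no such interpolation. For $\beta=1,2,4$, the flat and non-compact product formulas describe the spectrum of the sum and of the product of two independent invariant matrices over $\R$, $\C$ or $\mathbb H$. Positivity for all $\beta>0$ is part of Conjecture 2.1 of Gorin and Marcus \cite{GM}, and would follow from Stanley's conjecture on Jack polynomials \cite{Sta}. Positive Laplace representations of a single function are known \cite{MS}, and so is the positivity of the limit convolution as $N\to\infty$, $Nk\to c$ \cite{Mer}. But we know of no published value of $\beta>0$ other than $1,2,4$ for which the product formula holds for all $N$. Octonions give $\beta=8$ only for $N\leq3$ (see \cite{For,Li}).

We prove both formulas, for all $N$, when $\beta\in\{3,5,6,8,12\}$ (Theorem~\ref{thm}). This settles the two continuous parts of the conjecture of \cite{GM} at these values. The other values of $\beta$ are not reached, and neither is the compact form of the problem, with arguments on the unit circle, which is the one studied in \cite{BZ} for $N=3$.

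Our model replaces a pair of matrices $(A,B)$ by a ternary form, playing the part of $\det(z-sA-tB)$. The use of such forms for Horn's problem is due to Speyer \cite{Spe}. We put an explicit measure on them, and study it through the equation $gg'=V\cdot V$ on the corresponding curve, where $V$ is a polynomial with values in $\R^\beta$. For $\beta=1,2$ this is the relation between minors on which Dixon's construction of determinantal representations rests (see \cite{PV}). Clifford algebras were brought into Dyson processes by Bakry and Zani \cite{BZa}. Here they provide a weight, whose exponent is modelled on the cancellation of anomalies in gauged $\beta\gamma$ systems \cite{AMP}. No result of conformal field theory is used.

Section~\ref{s2} describes the product formulas. Section~\ref{s3} contains the computation which selects the five values of $\beta$. The curve model is defined in Section~\ref{s4}, and its marginals are computed in Section~\ref{s5} with the help of an auxiliary model. The product formulas are proved in Section~\ref{s6}.

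\section{Product formulas and Markov sequences}\label{s2}

Let $W_N=\{a\in\R^N: a_1\leq\dots\leq a_N\}$ and $W_N^+=\{a\in W_N: a_1>0\}$. We write $\Delta(a)=\prod_{i<j}|a_i-a_j|$ and $[a]=a_1\cdots a_N$, and $1/a$ denotes the inverses in increasing order. Put $k=\beta/2$ and $B_N=\Gamma(k)^N/\Gamma(Nk)$.

Let $a$ have distinct coordinates, and let $(w_i)$ have the Dirichlet law, with density proportional to $\prod w_i^{k-1}$ on the simplex. The zeros $a'\in W_{N-1}$ of $\sum w_i/(z-a_i)$ interlace with $a$, and have the Dixon--Anderson law \cite{And}
\begin{equation}\label{DA}
D(a,da')=B_N^{-1}\,\Delta(a)^{1-\beta}\Delta(a')\prod_{i,j}|a_i-a'_j|^{k-1}\,da'.
\end{equation}
A change of variables shows that, for $a\in W_N^+$,
\begin{equation}\label{inv}
\int\phi(a')\,D(1/a,da')=\int\phi(1/a')\,[a]^{(N-1)k}[a']^{-Nk}\,D(a,da').
\end{equation}

For $\lambda\in\C^N$, set $\lambda'=(\lambda_1-\lambda_N,\dots,\lambda_{N-1}-\lambda_N)$. Start from $\varphi_\lambda(a)=a^\lambda$ and $\psi_\lambda(a)=e^{\lambda a}$ when $N=1$, and define
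\begin{equation}\label{rec}
\varphi_\lambda(a)=[a]^{\lambda_N}\int\varphi_{\lambda'}(a')D(a,da'),\qquad
\psi_\lambda(a)=e^{\lambda_N\sum a_i}\int\psi_{\lambda'}(a')D(a,da').
\end{equation}
These functions extend continuously to $W_N^+$ and $W_N$. It is known \cite{OO,Saw,BG} that $\psi_\lambda$ is the Bessel function of type $A$ with multiplicity $k$, and that $\varphi_\lambda(e^x)$ is the Heckman--Opdam function $F_{\lambda+\rho}(x)$, with $\rho_i=k(N+1-2i)/2$. When $\lambda$ is a partition, $\varphi_\lambda=P_\lambda/P_\lambda(1,\dots,1)$, where $P_\lambda$ is the Jack polynomial with parameter $\alpha=1/k$.

\begin{definition}
The product formulas hold for $(N,\beta)$ if there are probability measures $\sigma_{a,b}$ on $W_N\cap[a_1+b_1,a_N+b_N]^N$, for $a,b\in W_N$, and $\mu_{a,b}$ on $W_N\cap[a_1b_1,a_Nb_N]^N$, for $a,b\in W_N^+$, such that for all $\lambda\in\C^N$
\begin{equation}\label{PF}
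\psi_\lambda(a)\psi_\lambda(b)=\int\psi_\lambda\,d\sigma_{a,b},\qquad
\varphi_\lambda(a)\varphi_\lambda(b)=\int\varphi_\lambda\,d\mu_{a,b}.
\end{equation}
\end{definition}

By weak compactness, it is enough to find these measures for almost every $(a,b)$. They are unique, because the Jack polynomials, as well as the Taylor coefficients of $\lambda\mapsto\psi_\lambda$, span the symmetric polynomials. Hence they depend continuously on $(a,b)$, and define commutative and associative convolutions. The Markov sequence problem is then solved as follows.

\begin{proposition}\label{MSP}
Assume that the product formulas hold. There is a Markov kernel $K$ on $X=W_N\cap[0,1]^N$ with $KP_\lambda=\ell_\lambda P_\lambda$ for all partitions $\lambda$ if and only if $\ell_\lambda=\int\varphi_\lambda\,d\nu$ for some probability measure $\nu$ on $X$.
\end{proposition}

\begin{pf}
Given $K$, take $\nu=K((1,\dots,1),\cdot)$. Conversely, the formula for partitions extends to $a,b\in X$ by compactness, and we take $K(a,\cdot)=\int\mu_{a,b}\,\nu(db)$.
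\end{pf}

\section{A measure on null vectors}\label{s3}

From now on $\beta\in\{3,5,6,8,12\}$. On $\C^\beta$, the dot is the bilinear product and $|\cdot|$ is the Hermitian norm. If $Q$ is a submersion, $\delta(Q(x))\,dx$ is the usual Leray measure on $\{Q=0\}$.

Let $\Sp=\Sp^+\oplus\Sp^-$ be the complex spin module of $\R^\beta$ if $\beta$ is even, and of $\R^{\beta+1}$ if $\beta$ is odd. Write $\dim\Sp^\pm=2h$. A vector $v\in\C^\beta$ acts on $\Sp$, exchanging $\Sp^+$ and $\Sp^-$, with $v^2=v\cdot v$ and $v^*=\bar v$. For an orthonormal basis $(e_\mu)$ of $\R^\beta$, let $e_I=\prod_{\mu\in I}e_\mu$. Let $\mathcal E$ and $\mathcal F$ be the real spans of the restrictions to $\Sp^+$ of the $e_I$ with $|I|$ even and odd respectively. On $\mathcal E$ we use the normalized trace $\tr=(2h)^{-1}\operatorname{Re}\operatorname{Trace}$, and for $\chi\in\mathcal F$ we put $\Pi\chi=\sum_\mu\tr(e_\mu\chi)e_\mu\in\R^\beta$. Two facts will be needed.
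\begin{itemize}
\item If $|I|$ is even and $0<|I|<\beta$, then $e_I$ has trace zero on $\Sp^\pm$.
\item The anti-Hermitian elements of $\mathcal E$ are spanned by the $e_I$ with $|I|=2$, together with those with $|I|=6$ when $\beta=6$ or $12$.
\end{itemize}
For the second, an even $e_I$ is anti-Hermitian exactly when $|I|\equiv2\bmod4$. For $\beta=8,12$ the volume element is $\pm1$ on $\Sp^+$, so that degree $\beta-2$ reduces to degree $2$.

Let $\cC=\{w\in\C^\beta\setminus\{0\}: w\cdot w=0\}$. Its points are the $w=x+iy=r(e_1+ie_2)$ with $r>0$ and $e_1,e_2$ orthonormal. We set $u(w)=e_1e_2\in\mathcal E$. It is unitary and anti-Hermitian, and depends only on the complex line through $w$. By homogeneity and invariance, $|w|^{4-\beta}\delta(w\cdot w)\,dw$ is a constant multiple of $r^{\beta-1}dr\,de$, where $de$ is the invariant measure on $2$-frames.

Fix a real skew-symmetric $n\times n$ matrix $S$ with $\|S\|<1$. For $w=x+iy\in\cC^n$, let $U=\operatorname{diag}(u(w_j))$. The operator $U+S$ on $(\Sp^+)^n$ is anti-Hermitian, and its inverse is bounded uniformly in $w$. Define
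\[
dm_S=|\det(U+S)|^{(4-\beta)/h}\prod_{j=1}^n|w_j|^{4-\beta}\delta(w_j\cdot w_j)\,dw_j,\qquad \pi(w)=y-Sx\in(\R^\beta)^n .
\]
The map $\pi$ is proper on the closure of $\cC^n$, since $|y|=|x|$ there. This closure is the union of the strata $\cC_J$, on which $w_j=0$ exactly for $j\in J$. We call $\zeta$ \emph{regular} if it is a regular value of $\pi$ on every stratum.

\begin{proposition}\label{key}
The map $\pi$ is a submersion on $\cC^n$. There is a number $\Psi(S)\in(0,\infty)$ such that $\int\delta(\pi(w)-\zeta)\,dm_S=\Psi(S)$ for every regular $\zeta$.
\end{proposition}

\begin{pf}
Let $G=(U+S)^{-1}$. Its blocks belong to $\mathcal E$, and the diagonal ones are anti-Hermitian. Fix $\dot\zeta\in(\R^\beta)^n$ and put $\chi_j=\sum_l\dot\zeta_lG_{lj}\in\mathcal F$, so that
$\chi_ju_j-\sum_lS_{jl}\chi_l=\dot\zeta_j$, where $u_j=u(w_j)$. The bounded vector field
\[
\dot x_j=\Pi\chi_j,\qquad \dot y_j=\Pi(\chi_ju_j)
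\]
therefore satisfies $\dot y-S\dot x=\dot\zeta$. We show that it is tangent to $\cC^n$ and has zero divergence for $m_S$.

Look at one factor and drop the index $j$. Complete $e_1,e_2$ to an orthonormal basis. Let $D_{\mu\nu}$ be the infinitesimal rotation $e_\mu\mapsto e_\nu$, $e_\nu\mapsto-e_\mu$ of this basis; it preserves Haar measure. Since $ue_2=e_1$ and $ue_1=-e_2$, our field is tangent to $\cC$, and is given by
\[
\tr(e_1\chi)\,\partial_r+\frac1r\sum_{\mu\geq2}\tr(e_\mu\chi)D_{1\mu}+\frac1r\sum_{\mu\geq3}\tr(ue_\mu\chi)D_{2\mu}.
\]
In particular $\pi$ is a submersion. If $\chi$ is frozen, the divergence for $r^{\beta-1}dr\,de$ vanishes: the radial term gives $(\beta-1)\tr(e_1\chi)/r$, the relations $D_{1\mu}e_\mu=-e_1$ give the opposite, and $D_{2\mu}(ue_\mu)=0$.

There remain the variations of $\chi$ and of the determinant. We have $D_{12}u=0$ and, for $\mu\geq3$, $D_{1\mu}u=e_\mu e_2$ and $D_{2\mu}u=e_1e_\mu$. With $H=G_{jj}$, a variation $du$ produces $d\chi=-\chi\,du\,H$ and $d\log|\det(U+S)|=2h\tr(H\,du)$. The contribution of this factor to the divergence is thus $r^{-1}\tr\big((2(4-\beta)\Xi'-\Xi)\chi\big)$, where
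\[
\Xi=\sum_{\mu\geq3}\big(e_\mu e_2He_\mu+e_1e_\mu Hue_\mu\big),\qquad
\Xi'=\sum_{\mu\geq3}\big(\tr(He_\mu e_2)\,e_\mu+\tr(He_1e_\mu)\,ue_\mu\big).
\]
We claim that
\begin{equation}\label{fierz}
\Xi=2(4-\beta)\,\Xi'\quad\text{for every anti-Hermitian }H\in\mathcal E .
\end{equation}
It is enough to take $H=e_I$, with $I$ as in the second fact above. If $H$ commutes with $u$, the two terms of $\Xi$ cancel, and $\Xi'=0$ by the first fact. Otherwise $H=e_2e_J$ or $H=e_1e_J$ with $J\subset\{3,\dots,\beta\}$, the two terms are equal, and $\Xi=2\sum e_\mu e_2He_\mu$. Now
\begin{equation}\label{count}
\sum_{\mu\geq3}e_\mu e_Je_\mu=(-1)^{|J|}(\beta-2-2|J|)\,e_J .
\end{equation}
For $|J|=1$ this gives $\Xi=2(4-\beta)e_J$ and $\Xi'=e_J$ in the first case, and $\Xi=-2(4-\beta)ue_J$ and $\Xi'=-ue_J$ in the second. The case $|J|=5$ occurs only for $\beta=12$. Then \eqref{count} vanishes, and so does $\Xi'$, which involves traces of degrees $4$, $6$ and $8$ only. This proves \eqref{fierz}.

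Let $\phi$ be smooth with compact support. Integrate by parts against $\phi\circ\pi$, multiplied by a cutoff at $r_j=\varepsilon$. The cutoff produces an error $O(\varepsilon^{\beta-1})$, so that $\int(\partial_{\dot\zeta}\phi)\circ\pi\,dm_S=0$. The image of $m_S$ is locally finite and nonzero, hence a positive multiple $\Psi(S)$ of Lebesgue measure.

This proves the formula for almost every $\zeta$, and it remains to check that the fibre integral is continuous at a regular $\zeta$. Near a point of the fibre lying in $\cC_J$, we may use $\pi$ as part of a coordinate system on the factors $j\notin J$, the $w_j$ with $j\in J$ being parameters. The part of this neighbourhood where some $r_j<\varepsilon$ then contributes $O(\varepsilon^\beta)$ to the fibre integrals, uniformly near $\zeta$. By properness, finitely many such neighbourhoods suffice. The remaining part, with a continuous cutoff, is continuous in $\zeta$ because $\pi$ is a submersion.
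\end{pf}

We set $\Psi=1$ when $n=0$. Exchanging $\Sp^+$ and $\Sp^-$ amounts to a reflection of $\R^\beta$, and does not change $\Psi(S)$. Neither does conjugating $S$ by a signed permutation.

\section{The curve model}\label{s4}

Let $\cH_N$ be the open set of real forms $f(s,t,z)$ of degree $N$, monic in $z$, such that $f(s,t,\cdot)$ has $N$ distinct real roots for every real $(s,t)\neq0$. We discard a null set and assume that the complex projective curve $C=\{f=0\}$ is nonsingular. We define $a,b\in W_N$ by
\[
f(1,0,z)=\prod(z-a_i),\qquad f(0,1,z)=\prod(z-b_i).
\]

Let $\cO_l$ be the space of real forms of degree $l$ modulo $f$, with $\cO_{-1}=0$. Volumes and determinants refer to the basis of monomials of degree less than $N$ in $z$, and quotient spaces carry the quotient volume. In what follows, $d$ is $N-1$ or $N+1$, and
\[
n=Nd/2,\qquad m=(N+d-3)/2 .
\]
Then $\cO_m$ consists of all the forms of degree $m$, and has dimension $n$.

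We call $g\in\cO_d$ \emph{positive} if $g\,\partial_zf>0$ at the real points of $C$. These $g$ form a nonempty open convex cone $\cO_d^+$. Almost all of them are \emph{generic}, meaning that their $2n$ zeros on $C$ are simple. Let $g$ be positive and generic, with set of zeros $Z$. As all the points of $C$ lying over a real $(s:t)$ are real, each $p\in Z$ may be written $(1,t_p,z_p)$ with $t_p\notin\R$. Forms are evaluated at these representatives. Let $Z^+=\{p\in Z:\operatorname{Im}t_p>0\}$, and
\[
\kappa_p=\frac1{2\pi i}\,(\partial_tg\,\partial_zf-\partial_zg\,\partial_tf)(p).
\]
Choose square roots $\sqrt{\kappa_p}$. For $\xi\in\cO_m$ and $p\in Z^+$, write $\xi(p)/\sqrt{\kappa_p}=x_p+iy_p$.

\begin{lemma}\label{skew}
The map $\xi\mapsto x$ is an isomorphism from $\cO_m$ onto $\R^n$, and $y=Sx$ for a skew-symmetric matrix $S$ with $\|S\|<1$.
\end{lemma}

\begin{pf}
Since $2m-d=N-3$, the differential $\xi^2dt/(g\,\partial_zf)$, written in the chart $s=1$, is holomorphic on $C\setminus Z$. Its residue at $p$ is $\xi(p)^2/(2\pi i\kappa_p)$. Its trace under the projection to the $t$-line is a rational differential, regular on the real projective line. For $\xi\neq0$ this trace is nonnegative there, and not identically zero. By the residue theorem in the upper half-plane, $\sum_{Z^+}\xi(p)^2/\kappa_p$ is real and positive. In other words, $x\cdot y=0$ and $|y|<|x|$.
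\end{pf}

Let $\theta$ be the absolute determinant of $\xi\mapsto x$, and put
\[
\Theta=\theta\prod_{p\in Z^+}|\kappa_p|^{1/2},\qquad R=\prod_i|g(0,1,b_i)| .
\]
We use the resultant of three ternary forms. It is symmetric up to sign, multiplicative, and given by Poisson's formula \cite[Ch.~3]{CLO}
\begin{equation}\label{poisson}
|\Res(f,g,Q)|=R^{\deg Q}\prod_{p\in Z}|Q(p)| .
\end{equation}

For $l\geq N+d-2$, evaluation is an isomorphism from $\cO_l/g\cO_{l-d}$ onto $\C^{Z^+}$, because $Z$ is a complete intersection. Let $\tau_l$ be its absolute determinant, and $\tau=\tau_{N+d-2}$. Multiplication by $s$ maps $\cO_l$ into $\cO_{l+1}$ and $\cO_{l-d}$ into $\cO_{l-d+1}$. Both cokernels are $\R[z]/f(0,1,z)$, on which $g$ has determinant $\pm R$. Hence
\begin{equation}\label{tau}
\tau_l=R^{-(l-N-d+2)}\,\tau .
\end{equation}

The density of our model is
\begin{equation}\label{omega}
\omega(f,g)=R^{\,\beta(N+d+1)/4-(N+d)}\;\tau^{\beta-3}\;\Theta^{8-3\beta}\;\Psi(S).
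\end{equation}

Suppose that $N\geq2$, and that $g$ has degree $N-1$ and is monic in $z$. Then $g$ is positive exactly when the roots of $f(s,t,\cdot)$ and $g(s,t,\cdot)$ interlace strictly for all $(s,t)\ne0$. Euclidean division gives
\begin{equation}\label{div}
f=(z-\alpha s-\alpha' t)\,g-\tilde f,\qquad \deg_z\tilde f\leq N-2 .
\end{equation}
So interlacing also means that $g\in\cH_{N-1}$ and that $\tilde f$ is positive on the curve $\{g=0\}$. The degree of $\tilde f$ is that of $g$ plus one, and $\omega(g,\tilde f)$ is defined.

\begin{lemma}\label{sym}
\begin{enumerate}
\item The measure $\omega(f,g)\,dg$ on $\cO^+_{N-1}$ is homogeneous of degree $Nk$.
\item In the situation of \eqref{div}, $\omega(f,g)=\omega(g,\tilde f)$.
\end{enumerate}
\end{lemma}

\begin{pf}
As functions of $g$, the quantities $R,\tau,\Theta,S$ are homogeneous of degrees $N,-\binom N2,0,0$. The total degree is $N(\beta N/2-2N+1)-(\beta-3)\binom N2+\binom{N+1}2=Nk$.

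The pairs $(f,g)$ and $(g,\tilde f)$ have the same sum of degrees, and the same $Z$, $m$, $\kappa_p$ and $R$. Hence they have the same $S$ and $\Theta$. In both cases, $\tau$ is the determinant of evaluation on the forms of degree $2N-3$, divided by the image of $(Q_1,Q_2)\mapsto Q_1f+Q_2g$. Indeed, replacing $f$ by $\tilde f$ is a unimodular change of $(Q_1,Q_2)$.
\end{pf}

\section{An auxiliary model for the marginals}\label{s5}

In this section $f$ is fixed. The sign $\simeq$ means equality up to a positive constant depending only on $N$ and $\beta$. We consider the triples
\begin{equation}\label{quad}
(g,V,g')\in\cO_d\times\cO_N^\beta\times\cO_{d'},\qquad gg'=V\cdot V,\qquad d+d'=2N .
\end{equation}
Primes denote the objects attached to $g'$. We use $\Sp^+$ for $g$ and $\Sp^-$ for $g'$, and every argument below applies with the roles of $g$ and $g'$ exchanged.

Let $\cY$ be the set of such triples for which $g$ is positive and generic, $V\neq0$, and $V$ vanishes at no point of $Z$. Such a triple is determined by $g$ and $V$, which are subject to $V(p)\in\cC$ for $p\in Z^+$. By Lemma~\ref{skew} and the submersion property in Proposition~\ref{key},
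\begin{equation}\label{onto}
\text{the map }\ \xi\mapsto(V(p)\cdot\xi(p))_{p\in Z}\ \text{ is onto from }\cO_m\otimes\C^\beta\text{ to }\C^Z .
\end{equation}
The equation \eqref{quad} is therefore submersive on $\cY$. Its Leray measure is
\begin{equation}\label{leray}
\delta(gg'-V\cdot V)\,dg\,dV\,dg'=\tau_{2N}\prod_{p\in Z^+}\delta(V(p)\cdot V(p))\,dg\,dV .
\end{equation}
The left side is symmetric, and so defines one measure on $\cY\cup\cY'$.

\begin{lemma}\label{full}
The set $\cY\cap\cY'$ has full measure in $\cY$ and in $\cY'$.
\end{lemma}

\begin{pf}
Fix $g$. It suffices to prove that $g'$ has simple zeros for almost every admissible $V$. Indeed, a real zero of $g'$ is multiple, and so is a common zero of $g'$ and $V$, since the latter lies outside $Z$.

If this failed, then by semialgebraicity $g'$ would have a multiple zero $q$, depending analytically on $V$, on some open subset of the manifold of admissible $V$. We would have $\dot g'(q)=0$ for every complexified tangent vector $\dot V$. Here $g\dot g'=2V\cdot\dot V$, and tangency means that $V\cdot\dot V=0$ on $Z$. Choose a complex form $L$ of degree $N-m\geq1$, with a simple zero at $q$ on $C$ and no other zero in $Z$.

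If $q\in Z$, use \eqref{onto} to find $\xi$ such that $V\cdot\xi$ vanishes on $Z\setminus\{q\}$ but not at $q$. Then $\dot V=L\xi$ is tangent and $\dot g'(q)\neq0$, a contradiction. So $q\notin Z$. By \eqref{onto}, any polynomial can be made tangent by adding a suitable $L\xi$, so that $\dot V(q)$ takes all values in $\C^\beta$. Hence $V(q)=0$ throughout the open set. Differentiating this identity shows that $\dot V(q)$ lies on a fixed complex line, again a contradiction.
\end{pf}

On $\cY$, with $U=\operatorname{diag}(u(V(p)))_{p\in Z^+}$, we define the weight
\[
\cW=R^{(1-d)/2}\,\tau^{-1}\,\Theta^2\,|\det(U+S)|^{1/h}\prod_{p\in Z^+}|V(p)| .
\]

\begin{lemma}\label{swap}
On $\cY\cap\cY'$, one has $\cW\simeq\cW'$.
\end{lemma}

\begin{pf}
Take an orthonormal pair $\epsilon_1,\epsilon_2\in\R^\beta$. Put $A=V\cdot(\epsilon_1+i\epsilon_2)$ and $A^-=V\cdot(\epsilon_1-i\epsilon_2)$, and let $V^\perp$ be the component of $V$ orthogonal to $\epsilon_1,\epsilon_2$. As $V$ does not vanish on $Z\cup Z'\cup(C\cap\{s=0\})$, we may choose the pair so that $A$ does not either. The projection $P=(1+i\epsilon_1\epsilon_2)/2$ has rank $h$ on $\Sp^\pm$, commutes with $V^\perp$, and satisfies
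\[
PV=V^\perp P+A\,\epsilon_1(1-P),\qquad V^\perp\cdot V^\perp=gg'-AA^- .
\]
Since $m+N=m'+d$, we may consider the map between spaces of equal dimension
\[
T:(\cO_m\otimes\Sp^+)\oplus(\cO_{m'}\otimes P\Sp^-)\to\cO_{m+N}\otimes P\Sp^-,\qquad T(\chi,\eta')=PV\chi-g\eta'.
\]
Let $T'$ be its primed version. We compute $|\det T|$ in two ways.

First reduce modulo $g$. Then $|\det T|$ is, up to a constant, $\tau_{m+N}^{-h}$ times the absolute determinant of $\chi\mapsto(PV(p)\chi(p))_{p\in Z}$. Let $\xi\in(\Sp^+)^n$ be the image of $\chi$ under the isomorphism of Lemma~\ref{skew}, which contributes $\theta^{2h}$. For $p\in Z^+$,
\[
\chi(p)=\sqrt{\kappa_p}\,(\xi+iS\xi)_p,\qquad \chi(\bar p)=\overline{\sqrt{\kappa_p}}\,(\xi-iS\xi)_p .
\]
Write $V(p)=re_1(1+iu)$ and $V(\bar p)=re_1(1-iu)$. These operators factor through the projections on the two eigenspaces of $u$, and the corresponding components of $(\xi\pm iS\xi)_p$ are those of $(\xi-US\xi)_p$. This contributes $|\det(U+S)|\prod_{Z^+}|\kappa_p|^h$.

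There remains, for each $p\in Z$, the square root of the determinant on $P\Sp^-$ of
\[
PV(p)V(p)^*P=V^\perp V^{\perp*}+|A|^2 .
\]
The right side is the sum of the scalar $|V^\perp|^2+|A|^2$ and of a bivector term whose square is $|V^\perp|^4-|AA^-|^2$. By the first fact of Section~\ref{s3}, this term is traceless on $P\Sp^-$. The determinant is therefore
\[
\big((|V^\perp|^2+|A|^2)^2-|V^\perp|^4+|AA^-|^2\big)^{h/2}=\big(2|A(p)|^2|V(p)|^2\big)^{h/2}.
\]
Collecting the factors and using \eqref{poisson} and \eqref{tau}, we obtain
\begin{equation}\label{first}
|\det T|\simeq|\Res(f,g,A)|^{h/2}\,\cW^{\,h}.
\end{equation}

Next reduce modulo $A$, which eliminates $(1-P)\chi$. With $\eta=P\chi$, the maps $T$ and $T'$ have the same absolute determinants as
\[
\bar T(\eta,\eta')=V^\perp\eta-g\eta',\qquad \bar T'(\eta,\eta')=V^\perp\eta'-g'\eta ,
\]
taken modulo $A$. They have the same source, and $V^\perp\bar T=-g\bar T'$.

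The spaces $\cO_l/A\cO_{l-N}$ that occur (complexified, with $l\geq2N-2$) are identified by powers of $s$ with the algebra of the scheme $\{f=A=0\}$. Their volumes change with $l$ as in \eqref{tau}. So, by Poisson's formula, multiplication by a square matrix $M$ of forms has absolute determinant $|\Res(f,A,\det M)|$.

Finally, $|\det(v:P\Sp^-\to P\Sp^+)|=|v\cdot v|^{h/2}$ for complex $v$ orthogonal to $\epsilon_1,\epsilon_2$. This is clear for real $v$, and for $\beta=3$. For $\beta\geq5$, the determinant divides a power of the irreducible polynomial $v\cdot v$, and the formula follows. We conclude that
\[
|\Res(f,A,gg')|^{h/2}\,|\det T|=|\Res(f,A,g)|^{h}\,|\det T'| .
\]
Together with \eqref{first} and its primed version, this proves the lemma.
\end{pf}

Let $\mathsf M$ be the measure \eqref{leray} multiplied by $\cW^{4-\beta}$. By the last two lemmas, $\mathsf M\simeq\mathsf M'$.

Let $L$ be a real form of degree $N-m$; this degree is $2$ if $d=N-1$, and $1$ if $d=N+1$. Assume that $L$ cuts $C$ in distinct real points, with chosen representatives $q_i$. For $L=t$ these are the $(1,0,a_i)$, and for $L=st$ we add the $(0,1,b_i)$. We write $\Gamma_k(dy)=\prod_iy_i^{k-1}dy_i$ on the positive orthant.

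\begin{lemma}\label{push}
The image of $\mathsf M$ under $(g,V,g')\mapsto\big(g,(|g'(q_i)|)_i\big)$ is
\[
\gamma_L\;\omega(f,g)\,dg\otimes\Gamma_k ,
\]
where $\gamma_L\in(0,\infty)$ depends only on $f$, $L$ and the $q_i$. Moreover $\gamma_t\simeq\Delta(a)^{-\beta}$ and $\gamma_{st}\simeq\Delta(a)^{-\beta}\Delta(b)^{-\beta}$.
\end{lemma}

\begin{pf}
Fix $g$, and let $v=(V(q_i))_i$. Evaluation identifies $\cO_N/L\cO_m$ with the space of values at the $q_i$. We may thus write $V=V_v+L\xi$, with $V_v$ linear in $v$ and $\xi\in\cO_m^\beta$. Then $dV=c_L^\beta\,d\xi\,dv$ for a constant $c_L$, and Vandermonde's formula gives $c_t=\Delta(a)^{-1}$ and $c_{st}=\Delta(a)^{-1}\Delta(b)^{-1}$. Put
\[
w_p=\frac{V(p)}{L(p)\sqrt{\kappa_p}},\qquad p\in Z^+ .
\]
By Lemma~\ref{skew}, $\pi(w)=\zeta(v)$ depends only on $v$, and $\xi\mapsto\operatorname{Re}w$ is affine with Jacobian $\theta^\beta$.

We claim that $\zeta(v)$ is regular for almost every $v$. We may assume $n>0$. If the claim fails, there is a $J$ such that the semialgebraic set of those $V$ for which $w$ is a critical point of $\pi$ on $\cC_J$ projects onto a set of values $v$ with nonempty interior. By Sard's theorem, this projection is a submersion at some smooth point $V$. So every $V_1\in\cO_N^\beta$ may be written $\dot V+L\xi$, where $\dot V=0$ on $J\cup\bar J$ and $V\cdot\dot V=0$ on the rest of $Z$.

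Let $\mathcal N$ be the space of families $(\sigma_p)_{p\in Z}$ of vectors of $\C^\beta$ such that $\sigma_p\in\C V(p)$ for $p\notin J\cup\bar J$, and $\sum_p\xi(p)\sigma_p=0$ for all $\xi\in\cO_m$. That $w$ is critical means that $\mathcal N\neq0$. The decomposition of $V_1$ shows that $\sum_p\sigma_p\cdot V_1(p)/L(p)=0$ for all $\sigma\in\mathcal N$ and all $V_1$. Hence $\mathcal N$ is stable under multiplication by $L_1/L$, for every form $L_1$ of the same degree as $L$. These functions separate the points of $Z$, so $\mathcal N$ contains a nonzero family supported at a single point. This contradicts the relation for $\xi=s^m$, and proves the claim.

We may now integrate over $\xi$ by Proposition~\ref{key}. We have
\[
\delta(V(p)\cdot V(p))=|L(p)|^{-4}|\kappa_p|^{-2}\delta(w_p\cdot w_p),\qquad |V(p)|=|L(p)|\,|\kappa_p|^{1/2}|w_p| .
\]
So the density of $(g,v)$ is
\[
c_L^\beta\,\tau_{2N}\,\Theta^{-\beta}\,\big(R^{(1-d)/2}\tau^{-1}\Theta^2\big)^{4-\beta}\,\Psi(S)\prod_{p\in Z^+}|L(p)|^{-\beta}.
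\]
Insert \eqref{tau} and \eqref{poisson}, with $\deg L=(N-d+3)/2$. The exponent of $R$ becomes
\[
-(N-d+2)+\frac{(4-\beta)(1-d)}2+\frac{\beta(N-d+3)}4=\frac{\beta(N+d+1)}4-(N+d),
\]
and the density is $c_L^\beta\,\omega(f,g)\,|\Res(f,g,L)|^{-k}$.

The resultant is $\prod_i|g(q_i)|$ times a factor independent of $g$, equal to $1$ for $L=t$ and $L=st$. Finally, $g'(q_i)=|v_i|^2/g(q_i)$, and the image of $|g(q_i)|^{-k}dv_i$ under $v_i\mapsto|g'(q_i)|$ is $\pi^k\Gamma(k)^{-1}y^{k-1}dy$.
\end{pf}

Comparing the two descriptions of $\mathsf M$ gives the marginals of $\omega$.

\begin{proposition}\label{marg}
There are a number $\Phi(f)\in(0,\infty]$ and a constant $c_N>0$ with the following properties.
\begin{enumerate}
\item Let a line cut $C$ in $N$ distinct real points $q_i$. The image of $\omega(f,g)\,dg$ on $\cO_{N-1}^+$ under $g\mapsto(|g(q_i)|)$ is a finite positive multiple of $\Phi(f)\Gamma_k$. For the line $t=0$, it is $\Phi(f)\Delta(a)^{-\beta}\,\Gamma_k$.
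\item The image of $\omega(f,g')\,dg'$ on $\cO_{N+1}^+$ under the absolute values at the $2N$ points $(1,0,a_i)$ and $(0,1,b_i)$ is $c_N\Phi(f)\Delta(a)^{-\beta}\Delta(b)^{-\beta}\,\Gamma_k$.
\end{enumerate}
\end{proposition}

\begin{pf}
Take $d=N-1$. Let $\phi\geq0$ be a function of the absolute values of $g$ on the line $L$, and $\phi'\geq0$ a function of the absolute values of $g'$ on $st=0$. Integrating $\phi\phi'$ against $\mathsf M\simeq\mathsf M'$, we get from Lemma~\ref{push}
\[
\gamma_{st}\int\phi\,\omega(f,g)\,dg\int\phi'\,d\Gamma_k\;\simeq\;\gamma_L\int\phi'\,\omega(f,g')\,dg'\int\phi\,d\Gamma_k .
\]
Fixing a positive $\Gamma_k$-integrable $\phi'$ gives the first assertion, and defines $\Phi(f)$. Fixing $\phi$ and $L=t$ then gives the second.
\end{pf}

\section{The product formulas}\label{s6}

We first show that, under $\Phi(f)\,df$, the roots $a$ and $b$ behave like the spectra of two independent matrices. For a form $g$ of degree $N-1$, we denote by $a'$, $b'$ the roots of $g(1,0,\cdot)$ and $g(0,1,\cdot)$.

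Let $\ell$ be a linear form which is positive on $\cO^+_{N-1}$, and let $\phi\geq0$ be homogeneous of degree $0$. By Lemma~\ref{sym},
\begin{equation}\label{polar}
\int_{\cO_{N-1}^+}e^{-\ell(g)}\phi(g)\,\omega(f,g)\,dg=\Gamma(Nk)\int_{g\text{ monic}}\ell(g)^{-Nk}\phi(g)\,\omega(f,g)\,dg .
\end{equation}

\begin{proposition}\label{tower}
There are a constant $C_N>0$ and probability measures $\PP^N_{a,b}$ such that
\[
\Phi(f)\,df=C_N\,\Delta(a)^\beta\Delta(b)^\beta\,da\,db\;\PP^N_{a,b}(df)\qquad\text{on }\cH_N .
\]
For $N\geq2$ and almost every $(a,b)$, draw $f$ from $\PP^N_{a,b}$, and then a monic $g\in\cO^+_{N-1}$ with density proportional to $\omega(f,g)$. Then $(a',b')$ has law $D(a,\cdot)\otimes D(b,\cdot)$ and, given $(a',b')$, the form $g$ has law $\PP^{N-1}_{a',b'}$.
\end{proposition}

\begin{pf}
For $N=1$, we have $f=z-as-bt$, $\omega(f,g)=g^{k-1}$ and $\Phi=1$. For $N\geq2$, consider the measure $\omega(f,g)\,df\,dg$ on monic interlacing pairs.

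On the line $t=0$, write $g/f=\sum w_i/(z-a_i)$. Then $\sum w_i$ is the leading coefficient of $g$, and $\prod|\partial_zf(1,0,a_i)|=\Delta(a)^2$. By Proposition~\ref{marg}, the image of $\omega(f,g)\,dg$ under $g\mapsto w$ is $\Phi(f)\Gamma_k$. So \eqref{polar}, with $\ell=\sum w_i$, shows that the marginal of $f$ is $B_N\Phi(f)\,df$.

Now fix $g$ instead. The change of variables $f\mapsto(\alpha,\alpha',\tilde f)$ in \eqref{div} has Jacobian $1$, and $\omega(f,g)=\omega(g,\tilde f)$. Apply the second part of Proposition~\ref{marg} to the curve $\{g=0\}$. We have $|\tilde f(1,0,a'_j)|=\prod_i|a_i-a'_j|$, and the Jacobian of $a\mapsto\big(\alpha,(\tilde f(1,0,a'_j))_j\big)$ is $\Delta(a)\Delta(a')$. The same holds for $b$. Therefore $(g,a,b)$ is distributed according to
\[
c_{N-1}\Phi(g)\,dg\;E(a',da)\,E(b',db),\qquad E(a',da)=\Delta(a')^{1-\beta}\Delta(a)\prod_{i,j}|a_i-a'_j|^{k-1}da ,
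\]
where $a$ interlaces with $a'$, and $b$ with $b'$. By \eqref{DA},
\[
\Delta(a')^\beta da'\,E(a',da)=B_N\,\Delta(a)^\beta da\,D(a,da') .
\]
The induction hypothesis then gives all the assertions. In particular, $\Phi$ is finite almost everywhere.
\end{pf}

\begin{theorem}\label{thm}
Let $\beta\in\{3,5,6,8,12\}$. The product formulas \eqref{PF} hold for every $N\geq1$. For almost every $(a,b)$, if $f$ has law $\PP^N_{a,b}$, then
\begin{enumerate}
\item $\sigma_{a,b}$ is the law of the roots of $z\mapsto f(1,1,z)$;
\item when $a,b\in W_N^+$, $\mu_{1/a,b}$ is the law of the roots of $s\mapsto f(s,-1,0)$.
\end{enumerate}
In particular, Proposition~\ref{MSP} describes all the Markov sequences of the Jack polynomials on $[0,1]^N$ for these values of $\beta$.
\end{theorem}

\begin{pf}
Let $\Lambda(s,t)$ be the largest root of $f(s,t,\cdot)$. By G\aa rding's theorem \cite{Gar}, $\Lambda$ is sublinear, and every real line through a point of the open convex cone $\cK=\{z>\Lambda(s,t)\}$ meets $C$ at real points only. Such a line is not tangent to $C$, since otherwise a nearby line through the same point of $\cK$ would have non-real intersections. So, at a real point of $C$, the derivatives of $f$ in all the directions of $\cK$ are nonzero, with the sign of $\partial_zf$.

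We argue by induction on $N$, the case $N=1$ being clear. Let $(f,g)$ be as in Proposition~\ref{tower}. Since $D(a,\cdot)\otimes D(b,\cdot)$ is absolutely continuous, it does no harm that the induction hypothesis holds only almost everywhere.

\smallskip
{\it Addition.} Let $c$ and $c'$ be the roots of $f(1,1,\cdot)$ and $g(1,1,\cdot)$. Then $\sum c_i=\sum a_i+\sum b_i$, and the sublinearity of $\Lambda$ gives $c_i\in[a_1+b_1,a_N+b_N]$. Write $g/f=\sum w_i/(z-c_i)$ on the line $s=t$. By Proposition~\ref{marg} and \eqref{polar}, the $w_i$ have the Dirichlet law given $f$. So $c'$ has law $D(c,\cdot)$ given $f$. In the same way, $a'$ has law $D(a,\cdot)$ given $f$, which we shall use below. By \eqref{rec}, Proposition~\ref{tower} and the induction hypothesis,
\begin{align*}
\E\,\psi_\lambda(c)&=e^{\lambda_N(\sum a_i+\sum b_i)}\,\E\,\psi_{\lambda'}(c')\\
&=e^{\lambda_N(\sum a_i+\sum b_i)}\iint\psi_{\lambda'}(a')\psi_{\lambda'}(b')\,D(a,da')D(b,db')=\psi_\lambda(a)\psi_\lambda(b).
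\end{align*}

{\it Multiplication.} Let $a,b\in W_N^+$, so that $(-1,0,0)\in\cK$. Then
\[
f(s,-1,0)=[a]\prod(c_i-s),\qquad [c]=[b]/[a],
\]
where the $c_i$ are real and distinct. They lie in $[b_1/a_N,b_N/a_1]$. Indeed, by sublinearity, $(s,-1,0)\in\cK$ for $s<b_1/a_N$, and $(-s,1,0)\in\cK$ for $s>b_N/a_1$.

Let $c'$ be the roots of $g(s,-1,0)$, and write
\[
\frac{g(s,-1,0)}{f(s,-1,0)}=\sum\frac{w_i}{c_i-s},\qquad w_i=-\frac{g}{\partial_sf}(c_i,-1,0).
\]
The $w_i$ are positive on $\cO^+_{N-1}$, and $\sum w_i=[a']/[a]$ when $g$ is monic. Apply Proposition~\ref{marg} to the line $z=0$, and \eqref{polar} with $\ell=\sum w_i$. We find that, given $f$, the law of $g$ weighted by $[a']^{-Nk}$ makes $c'$ distributed according to $D(c,\cdot)$. The normalizing constant is given by \eqref{inv}, since $a'$ has law $D(a,\cdot)$ given $f$. Thus
\[
\varphi_\lambda(c)=([b]/[a])^{\lambda_N}\;\E\Big([a]^{(N-1)k}[a']^{-Nk}\,\varphi_{\lambda'}(c')\,\Big|\,f\Big).
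\]
Take expectations, and condition on $(a',b')$. Proposition~\ref{tower} and the induction hypothesis give
\[
\E\,\varphi_\lambda(c)=([b]/[a])^{\lambda_N}\iint[a]^{(N-1)k}[a']^{-Nk}\,\varphi_{\lambda'}(1/a')\,\varphi_{\lambda'}(b')\,D(a,da')D(b,db').
\]
By \eqref{inv} and \eqref{rec}, this is $\varphi_\lambda(1/a)\varphi_\lambda(b)$.

\smallskip
Both formulas therefore hold for almost every $(a,b)$, for all $\lambda$ at once by continuity in $\lambda$. As observed in Section~\ref{s2}, they extend to every $(a,b)$.
\end{pf}

\begin{remark}
By the theorem of Helton and Vinnikov \cite{HV}, every $f\in\cH_N$ is of the form $\det(z-sA-tB)$ with $A,B$ real symmetric. Hence $\sigma_{a,b}$ and $\mu_{a,b}$ are carried by the solution sets of the additive and multiplicative Horn problems.
\end{remark}

\begin{remark}
For $\beta=7,9,10,11$, the identity \eqref{fierz} fails in degree $6$, because \eqref{count} produces the factor $12-\beta$. This limits the method, and says nothing against the conjecture. Our values, together with $\beta=4$, are the numbers $2+h^\vee/3$, where $h^\vee$ is the dual Coxeter number of $A_2,D_4,F_4,E_6,E_7$ or $E_8$. These algebras belong to Deligne's exceptional series \cite{Del}. The remaining members $A_1$ and $G_2$ suggest $\beta=8/3$ and $\beta=10/3$, which we have not treated.
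\end{remark}

\begin{remark}
For unitary $A$ and $B$, the curve $\det(z-sA-tB)=0$ is not real, and Lemma~\ref{skew} is lost. The hypergroup property on the torus for these multiplicities thus requires another model.
\end{remark}

\end{document}
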